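\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}\newcommand{\I}{\mathcal I}\newcommand{\D}{\mathcal D'}
\newcommand{\cL}{\mathcal L}\newcommand{\Sch}{\mathcal S}\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Cohomological equations and invariant distributions\\ for minimal foliations of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cohomological equation over any minimal finitely generated group of $C^\infty$ circle diffeomorphisms, and over the holonomy of any minimal $C^\infty$ foliation of codimension one on a closed manifold. In the absence of an invariant measure, we determine the invariant distributions, up to finitely many periods, in terms of a finite set of cusps. We show that the space of coboundaries is closed if and only if it has finite codimension, and that this fails in exactly two situations: Liouville rotation numbers and flat cusps. In particular, the top leafwise cohomology of a minimal real-analytic foliation of codimension one with holonomy is finite dimensional.
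\end{abstract}

\section{Introduction}

Given diffeomorphisms $s_1,\dots,s_d$ of the circle $\T=\R/\Z$ and a function $\phi\in C^\infty(\T)$, consider the equation
\begin{equation}\label{CE}
\sum_{j=1}^d(u_j\circ s_j-u_j)=\phi ,
\end{equation}
with unknowns $u_j\in C^\infty(\T)$. For $d=1$ this is the usual cohomological equation. In general its cokernel depends only on the group generated by the $s_j$. Haefliger \cite{Ha} defined the same space for the holonomy pseudogroup of a foliation, and identified it with the leafwise cohomology of top degree.

Two questions have to be answered in order to understand \eqref{CE}:
\begin{itemize}
\item[\textit{(i)}] which distributions are invariant, and therefore obstruct the existence of solutions?
\item[\textit{(ii)}] are they the only obstructions, that is, is the space of coboundaries closed?
\end{itemize}

Avila and Kocsard \cite{AK} settled both for a single minimal diffeomorphism: the invariant measure spans the invariant distributions, and the coboundaries are closed exactly for Diophantine rotation numbers. See \cite{NT} for distributions of order one in low regularity, and \cite{Pe} for related questions on commuting maps. Without an invariant measure, the computations we know concern homogeneous examples: Fuchsian groups \cite{HL,BO} and weak stable foliations of algebraic Anosov flows \cite{ET,MT}. Here we treat all minimal groups and all minimal foliations of codimension one.

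\subsection{Cohomological equations over minimal systems}

By a \emph{minimal system} we mean a pseudogroup $\Gamma$ on $\T$ of one of two kinds:
\begin{itemize}
\item the pseudogroup generated by a finitely generated group $G\subset\mathrm{Diff}^\infty_+(\T)$ whose orbits are all dense;
\item the holonomy pseudogroup, on a closed transversal, of an oriented and transversely oriented $C^\infty$ foliation $\F$ of codimension one on a closed manifold $M$, whose leaves are all dense.
\end{itemize}
We put $b(\Gamma):=b_1(G)+1$ in the first case and $b(\Gamma):=b_1(M)$ in the second, where $b_1$ is the first Betti number.

Let $B^0(\Gamma)\subset C^\infty(\T)$ be spanned by the functions $\psi\circ g-\psi$, where $g\in\Gamma$ and $\psi$ has compact support in the range of $g$. For a group, this is the set of $\phi$ for which \eqref{CE} can be solved. For a foliation, the quotient
\[H(\Gamma):=C^\infty(\T)/B^0(\Gamma)\]
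is isomorphic to the top leafwise cohomology $H^{\rm top}(\F)$ \cite[\S3]{Ha}. We call $\Gamma$ \emph{cohomologically stable} if $B^0(\Gamma)$ is closed. The annihilator of $B^0(\Gamma)$ is the space $\D(\Gamma)$ of \emph{invariant distributions}. We also need the space $\I(\Gamma)$ of \emph{invariant generalized functions}: these are the continuous functionals $u$ on smooth $1$-forms such that $u\circ g=u$ for all $g\in\Gamma$.

Call $\xi\in\T$ a \emph{cusp point} if $\sup_{g\in\Gamma}Dg(\xi)<\infty$, and call its orbit a \emph{cusp}. A germ of $\Gamma$ fixing a cusp point has derivative $1$ there. The \emph{order} $\kappa(\xi)$ is the least $k\ge1$ for which some germ of $\Gamma$ has the form
\[x\mapsto x+a(x-\xi)^{k+1}+\cdots,\qquad a\neq0.\]
If there is no such germ, we put $\kappa(\xi)=\infty$ and call the cusp \emph{flat}. The order is constant along the orbit. Let $\kappa(\Gamma)$ be the sum of the orders of all cusps.

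\begin{thmA}
Let $\Gamma$ be a minimal system without invariant probability measure. Then $\Gamma$ has finitely many cusps, every cusp point is fixed by a nontrivial germ, and
\[\dim\I(\Gamma)=\max\{1,\kappa(\Gamma)\}.\]
Consequently,
\[\max\{0,\kappa(\Gamma)-1\}\le\dim\D(\Gamma)\le\max\{0,\kappa(\Gamma)-1\}+b(\Gamma).\]
\end{thmA}

If $\Gamma$ does preserve a probability measure, it is generated by commuting diffeomorphisms $s_1,\dots,s_d$ that are topologically conjugate to rotations by some angles $\theta_j$ (see \S\ref{sec:dich}). In this case $\dim\D(\Gamma)=1$ by \cite{AK}. We call such a system \emph{Diophantine} if there are $c,\tau>0$ with $\max_j\dist(q\theta_j,\Z)\ge cq^{-\tau}$ for all integers $q\geq1$.

\begin{thmB}
For any minimal system $\Gamma$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ is cohomologically stable;
\item[(ii)] $H(\Gamma)$ is finite dimensional;
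\item[(iii)] either $\Gamma$ is Diophantine, or it has no invariant probability measure and no flat cusp.
\end{itemize}
\end{thmB}

Flat cusps do occur. The minimal smooth action of Thompson's group constructed by Ghys and Sergiescu \cite{GS} has one (see \cite[Theorem B]{DKN2}). This action is therefore unstable and has infinitely many independent invariant distributions. The analytic case is different.

\begin{corC}
If $\F$ is a foliation as above which is real-analytic and has a leaf with nontrivial holonomy, then $H^{\rm top}(\F)$ is finite dimensional. Likewise, over a minimal group of real-analytic diffeomorphisms without invariant probability measure, \eqref{CE} is solvable for every $\phi$ in a closed subspace of finite codimension.
\end{corC}

The upper bound in Theorem A is attained by the weak stable foliation of the geodesic flow of a closed hyperbolic surface \cite{HL}. At the other extreme, $H(\Gamma)=0$ when there is no invariant measure and $\Gamma$ is not locally discrete (Proposition~\ref{prop:nondiscrete}).

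\subsection{Foliations by minimal hypersurfaces}

Haefliger's purpose in \cite{Ha} was to decide which Riemannian metrics along the leaves come from a metric on $M$ for which the leaves have zero mean curvature. We can now say exactly when all of them do.

\begin{corD}
Let $\F$ be a foliation as above, with holonomy pseudogroup $\Gamma$. Every smooth leafwise metric extends to a metric on $M$ making all leaves minimal hypersurfaces if and only if either $\Gamma$ is Diophantine, or $\F$ has nontrivial holonomy and $\kappa(\Gamma)\le1$.
\end{corD}

\subsection{Non-expandable points}

The proofs need control of the points where no element of $\Gamma$ expands. Deroin, Kleptsyn and Navas \cite{DKN2} introduced for this purpose their property $(\star)$: on each side, such a point is an isolated fixed point of some element. It has been verified for several classes of groups \cite{DKN3,Al}; see also \cite{Cz}. We cannot assume it, so we prove it for our systems in \S\ref{sec:cusps}. By \cite{DKN2}, Lebesgue ergodicity is a by-product; for us this is just the case of bounded elements of $\I(\Gamma)$.

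That section uses classical cross-ratio estimates, written through the Liouville cocycle as in \cite{Na}, and the picture of cusps as disjoint horoballs. Studying the growth of the derivatives at a non-expandable point is an idea from \cite{DKN3}. In \S\ref{sec:transfer} we use a transfer operator to attach a \emph{polar part} at the cusps to each $u\in\I(\Gamma)$. In \S\ref{sec:eisenstein} we realize polar parts by analogues of Eisenstein series, regularized by raising the exponent as in Patterson's construction \cite{Pa}. Moving the pole slightly off a flat cusp then yields instability.

\subsection{Some open questions}

Theorem A does not say which periods occur.

\begin{question}
For a locally discrete system, what is the exact codimension in $\D(\Gamma)$ of the derivatives of elements of $\I(\Gamma)$?
\end{question}

\begin{question}
Which non-minimal foliations of codimension one have finite dimensional top leafwise cohomology?
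\end{question}

\section{Preliminaries}

\subsection{General notations}

Points of a short arc are treated as real numbers. We write $|J|$ for the length of an arc and $A^r$ for the closed $r$-neighborhood of a set $A$. The letter $C$ denotes positive constants which may change from line to line, and $A\asymp B$ means $B/C\le A\le CB$.

The nonlinearity $Ng=D^2g/Dg$ and the Schwarzian derivative $\Sch g=DNg-\frac12(Ng)^2$ satisfy
\[N(f\circ g)=(Nf\circ g)Dg+Ng,\qquad \Sch(f\circ g)=(\Sch f\circ g)(Dg)^2+\Sch g.\]
Differentiating the first formula and arguing by induction on $m$ gives the following standard estimate.

\begin{lemma}\label{lem:standard}
Let $g_k=f_{k-1}\cdots f_0$ be defined on an arc $I$. Suppose that $\sum_k\sup_IDg_k\le A$ and $\|Nf_k\|_{C^m}\le A_m$ for all $k,m$. Then $\|Ng_k\|_{C^m}$ and $|D^{m+1}g_k|/Dg_k$ are bounded on $I$ in terms of $A,A_0,\dots,A_m$ only.
\end{lemma}

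Both kinds of minimal systems are compactly generated. That is, there are a finite set $S\subset\Gamma$, open arcs $V_s$ and a number $\delta>0$ with the following properties. Each $s\in S$ is defined on an open arc containing $V_s^\delta$. Each germ of $\Gamma$ at a point $x$ is the germ of a \emph{word} $s_{n-1}\cdots s_0$ with $s_{k-1}\cdots s_0(x)\in V_{s_k}$ for all $k<n$.

\subsection{Coboundaries and invariant distributions}

We identify the form $\omega\,dx$ with the function $\omega$, and put $g^*\omega=(\omega\circ g)Dg$. Let $B^1=B^1(\Gamma)$ be spanned by the forms $g^*\omega-\omega$, with $\omega$ compactly supported in the range of $g$. Its annihilator is $\I(\Gamma)$. By partitions of unity and telescoping, $B^1$ is the image of the continuous map
\[\partial\colon(\eta_s)_{s\in S}\mapsto\sum_s(s^*\eta_s-\eta_s),\qquad \supp\eta_s\subset s(\overline{V_s}),\]
and $B^0=B^0(\Gamma)$ has the analogous description.

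\begin{lemma}\label{lem:soft}
\begin{itemize}
\item[(a)] Each of the following implies the next: $B^1$ has finite codimension; $B^0$ has finite codimension; $B^0$ is closed; $B^1$ is closed.
\item[(b)] If $B^1$ is closed, there are $m,C$ such that each $\omega\in B^1$ equals $\partial(\eta_s)$ with $\|\eta_s\|_{C^2}\le C\|\omega\|_{C^m}$.
\item[(c)] Differentiation maps $\I(\Gamma)$ to $\D(\Gamma)$. Its kernel consists of the constants, and its image has codimension at most $b(\Gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
The space $DB^0$ is the image under $\partial$ of the families with $\int\eta_s=0$ for all $s$. So it has finite codimension in $B^1$. The operator $D$ on $C^\infty(\T)$ has one-dimensional kernel and cokernel. Moreover, a continuous map of Fr\'echet spaces whose image has finite codimension has closed image. These facts give (a), and (b) is the open mapping theorem.

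In (c) only the codimension needs proof. For a group, any $T\in\D(\Gamma)$ with $\langle T,1\rangle=0$ is a derivative $Du$. Then $g\mapsto u\circ g-u$ is a homomorphism $G\to\R$, which vanishes exactly when $u\in\I(\Gamma)$. For a foliation, $T$ pulls back in foliated charts to a closed current of degree one on $M$. If this current is exact, its primitive is constant along plaques, and so defines $u\in\I(\Gamma)$ with $Du=T$.
\end{proof}

\subsection{Invariant measures and hyperbolic fixed points}\label{sec:dich}

If $\Gamma$ preserves no probability measure, then some element of $\Gamma$ has a fixed point with derivative different from $1$. This is a form of Sacksteder's theorem; see \cite{DKN1,DK}.

If $\Gamma$ preserves a probability measure $\mu$, then $\mu$ has full support and no atoms. In the coordinate $x\mapsto\mu[0,x]$, all germs of $\Gamma$ are translations. By minimality, a translation that occurs at one point occurs at every point. So $\Gamma$ is generated by finitely many commuting smooth diffeomorphisms of $\T$, which are rotations in this coordinate. One of them has irrational rotation number, and \cite[Theorem A]{AK} gives
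\begin{equation}\label{AK}
\D(\Gamma)=\R\mu,\qquad\text{and hence}\qquad \I(\Gamma)=\R .
\end{equation}
For a minimal foliation, this case occurs exactly when all leaves have trivial holonomy \cite{Sa}.

\section{Proof of the corollaries}

In this section we take Theorems A and B for granted.

\subsection{Corollary C}
There is no invariant probability measure. By Theorem A every cusp point is fixed by a nontrivial germ. This germ is analytic in a suitable chart, so the cusp is not flat. Now apply Theorem B.

\subsection{Corollary D}
Integration along the leaves maps the leafwise forms of top degree onto $H(\Gamma)$. By \cite[Theorem 4.1]{Ha}, a leafwise metric has the required extension if and only if the class $[\phi]\in H(\Gamma)$ of its volume form satisfies $D\phi\in B^1$. Volume forms span all leafwise forms of top degree. Hence every metric extends if and only if $B^1=\{\omega:\int\omega=0\}$, that is, if and only if $B^1$ is closed and $\I(\Gamma)=\R$.

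If this equality holds, then $\Gamma$ is stable by Lemma~\ref{lem:soft}(a). Conversely, stability implies that $B^1$ is closed. The corollary now follows from Theorems A and B and \eqref{AK}.

\section{Distortion estimates and cusps}\label{sec:cusps}

In \S\S\ref{sec:cusps}--\ref{sec:eisenstein} we assume that $\Gamma$ has no invariant probability measure. Define the \emph{weight}
\[w(x):=\Big(\sup_{g\in\Gamma}Dg(x)\Big)^{-1}\in[0,1].\]
It satisfies $w(gx)=Dg(x)w(x)$, and it is positive exactly at the cusp points.

\subsection{First entries}

Fix $C_0$ bounding $|\log Ds|$, $|Ns|$, $|\Sch s|$ and $\big|\partial_u\partial_v\log\frac{s(v)-s(u)}{v-u}\big|$ on $V_s^\delta$, for all $s\in S$. Decrease $\delta$ so that $C_0\delta\le1/100$. For $J=(a,b)$ put
\[\rho_J(x)=\frac1{x-a}+\frac1{b-x}.\]
If $x\in J\subset V_s^\delta$, integrating the mixed derivative over $[a,x]\times[x,b]$ and over $[a,x]^2$ gives
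\begin{align}
\left|\log\frac{\rho_{sJ}(sx)\,Ds(x)}{\rho_J(x)}\right|&\le C_0(x-a)(b-x),\label{cr1}\\
\left|\log\frac{Ds(a)\,Ds(x)\,(x-a)^2}{(s(x)-s(a))^2}\right|&\le C_0(x-a)^2.\label{cr2}
\end{align}

The orbit of a hyperbolic fixed point is dense. So we can fix a finite set $P$ of hyperbolic fixed points which cuts $\T$ into arcs of length at most $\delta$.

\begin{lemma}\label{lem:hyp}
There is $C_1$ such that, for every $p\in P$:
\begin{itemize}
\item[(a)] $w(y)\le C_1\dist(y,p)$ for all $y\in\T$;
\item[(b)] for all $r\in(0,1]$ and $z\in\T$, some germ $\varphi\in\Gamma$ at $z$ satisfies $\dist(\varphi(z),p)<r$, $\ r/C_1\le D\varphi(z)\le C_1r$ and $|N\varphi(z)|\le C_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f\in\Gamma$ fix $p$ and contract uniformly a closed arc $W$ around it. The maps $f^n|_W$ have bounded nonlinearity. For (a), if $y\in W\setminus\{p\}$, apply $f^{-1}$ until the point leaves $f(W)$; the derivative is then $\asymp 1/|y-p|$. The other cases are trivial. For (b), finitely many elements of $\Gamma$, restricted to compact subsets of their domains, suffice to move every point into $W$. Compose them with the first $f^n$ such that $|f^n(W)|<r$.
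\end{proof}

\begin{lemma}\label{lem:chain}
Let $U\subset\T$ be open and nonempty. There are $x_0\in U$, $n\ge0$ and $s_0,\dots,s_{n-1}\in S$ with the following property. Let $J$ be any open arc with $x_0\in J\subset U$ and $|J|\le\delta$. Put
\[g_k=s_{k-1}\cdots s_0,\qquad x_k=g_k(x_0),\qquad J_k=g_k(J)=(a_k,b_k).\]
Then $J_k\subset V_{s_k}^\delta$ for $k<n$, the point $x_n$ lies in $P$, and $x_l\notin U\cup J_k$ whenever $l>k$. Moreover,
\begin{equation}\label{area}
\sum_{k<n}(x_k-a_k)(b_k-x_k)\le\delta .
\end{equation}
\end{lemma}

\begin{proof}
Put $U_0=U$. As long as $U_m$ misses $P$, its components have length at most $\delta$. In that case let $U_{m+1}$ be the union of $U_m$ and the arcs $s(I)$, where $s\in S$ and $I$ is a component of $U_m$ meeting $V_s$. By minimality, some $U_m$ contains a point of $P$.

Let $\tau(x)$ be the first $m$ with $x\in U_m$. If $\tau(x)>0$, then $x=s(x')$, where $x'$ lies in a component of $U_{\tau(x)-1}$ meeting $V_s$. Going backwards from the point of $P$ we obtain $x_0,\dots,x_n$ with $0=\tau(x_0)<\dots<\tau(x_n)$. By induction $J_k\subset U_{\tau(x_k)}$: the arc $J_k$ is then contained in the component of $U_{\tau(x_{k+1})-1}$ to which $s_k$ was applied. This proves everything but \eqref{area}, and shows that $|J_k|\le\delta$ for $k<n$.

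The set of arcs $(u,v)$ of length at most $\delta$ has measure $\delta$ for $du\,dv$. Those with $x_k\in(u,v)\subset J_k$ form a subset of measure $(x_k-a_k)(b_k-x_k)$. These subsets are disjoint, because $x_l\notin J_k$ for $l>k$.
\end{proof}

In the next two lemmas we keep this notation, and write $d_k=\dist(x_k,\partial J_k)$ and $d=d_0$.

\begin{lemma}\label{lem:koebe}
We have $d\,Dg_k(x_0)\le4d_k$ for $k\le n$. On $W=[x_0-d/4,x_0+d/4]$ we have $Dg_k\asymp d_k/d$ and $|Ng_n|\le C/d$, with constants independent of $U$ and $J$.
\end{lemma}

\begin{proof}
Put $A_k(u)=(g_k(u)-a_k)(b_k-g_k(u))$ and $A=\sum_{k<n}A_k$. By \eqref{cr1}, at any $u\in J$ with $C_0A(u)\le\log2$ we have
\begin{equation}\label{hyp}
\tfrac12\rho_J(u)\le\rho_{J_k}(g_ku)\,Dg_k(u)\le2\rho_J(u),\qquad k\le n.
\end{equation}
By \eqref{area} this holds at $x_0$. Since $1/d_k\le\rho_{J_k}(x_k)\le2/d_k$, the first assertion follows.

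Where \eqref{hyp} holds, $|D\log A_k|\le2\rho_J$. Also $\rho_J\le8/(3d)$ on $W$. So, as we move from $x_0$ inside $W$, each $A_k$ changes by a factor at most $e^{4/3}<4$ for as long as $C_0A\le\log2$. As $4C_0\delta<\log2$, this persists on all of $W$. Now $\rho_{J_k}\circ g_k=|J_k|/A_k$, and \eqref{hyp} gives $Dg_k\asymp d_k/d$ on $W$.

Finally $d_k^2\le A_k(x_0)$, so on $W$
\[|\Sch g_n|\le C_0\sum_{k<n}(Dg_k)^2\le C/d^2.\]
The function $\psi=(Dg_n)^{-1/2}$ satisfies $\psi\asymp\psi(x_0)$ and $D^2\psi=-\frac12(\Sch g_n)\psi$ on $W$. Hence $|Ng_n|=2|D\psi|/\psi\le C/d$.
\end{proof}

\subsection{Separation of cusp points}

Let $U_K$ be the union of all open arcs $(y,y')$ of length at most $\min\{w(y),w(y')\}/K$.

\begin{lemma}\label{lem:weights}
If $K$ is large enough, the following holds for all $U$ and $J$. Suppose none of $x_1,\dots,x_{n-1}$ lies in $U_K$. Then an endpoint $a$ of $J$ nearest to $x_0$ satisfies $w(a)<Kd$.
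\end{lemma}

\begin{proof}
By symmetry let $a=a_0$, and suppose $w(a)\ge Kd$. Put
\[R_k=x_k-a_k,\qquad r_k=d\,Dg_k(x_0),\qquad w_k=w(a_k),\qquad H_k=\frac{w_kr_k}{R_k^2}.\]
Then $H_0\ge K$, and $H_{k+1}\ge e^{-C_0R_k^2}H_k$ by \eqref{cr2}. Lemma~\ref{lem:koebe} gives $r_k\le4d_k\le4R_k$. So $H_n\le4C_1$ by Lemma~\ref{lem:hyp}(a). For $K>8C_1$, we reach a contradiction by proving inductively that $H_k\ge K/2$ for all $k\le n$.

Assume this for $k<m$. Then $R_k\le8w_k/K$ for such $k$. Given powers of two $R$ and $v$, consider the class of indices $1\le k<m$ with
\[R<R_k\le2R,\qquad v<w_k\le2v.\]
If the class is nonempty, then $v<1$ and $R<16v/K$. For its indices,
\[d_k\ge \frac{r_k}4\ge\frac{KR_k^2}{8w_k}\ge\frac{KR^2}{16v}.\]
Since $x_l\notin J_k$ for $l>k$, the points $x_k$ of the class are at mutual distance at least $KR^2/(16v)$.

Cut $\T$ into at most $2K/v$ arcs of length at most $v/K$. Consider the indices of the class for which $a_k$ lies in a given arc, and let $a^*$ be the rightmost of these $a_k$. We have $(a_k,a^*)\subset U_K$ and $x_k\notin U_K$, so $x_k\in[a^*,a^*+2R]$. There are thus at most $1+32v/(KR)\le48v/(KR)$ such indices. Hence the whole class has at most $96/R$ elements.

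For $K\ge16$, each $R$ admits at most $\log_2(1/R)$ values of $v$. As $R_0\le1/K$, we get
\[\sum_{k<m}R_k^2\le K^{-2}+384\sum_{R<16/K}R\log_2(1/R),\]
where the last sum is over powers of two. The right side tends to $0$ as $K\to\infty$. So $H_m\ge K/2$ if $K$ is large.
\end{proof}

Fix such a $K\ge1/\delta$, and let $Z(t)$ be the number of points of weight at least $t$.

\begin{proposition}\label{prop:sep}
\begin{itemize}
\item[(a)] Distinct points satisfy $\dist(y,y')>\min\{w(y),w(y')\}/K$. In particular $Z(t)\le K/t$ for $t>0$.
\item[(b)] There is $C_2\ge\max\{1,C_0\}$ with the following property. For each open arc $J$ with $|J|\le\delta$ there is $d>\min_{\partial J}w/K$ such that every $z\in\T$ admits a germ $\varphi\in\Gamma$ with
\[\varphi(z)\in J,\quad\dist(\varphi(z),\partial J)\le2d,\quad D\varphi(z)\ge d/C_2,\quad|N\varphi(z)|\le C_2.\]
\end{itemize}
\end{proposition}

\begin{proof}
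Suppose $U_K\ne\emptyset$. Apply Lemma~\ref{lem:chain} to $U=U_K$, and take for $J$ one of the arcs defining $U_K$ that contains $x_0$. Both its endpoints have weight at least $K|J|>Kd$, which contradicts Lemma~\ref{lem:weights}. This proves (a).

For (b), apply Lemma~\ref{lem:chain} to $U=J$. As $U_K$ is empty, Lemma~\ref{lem:weights} gives the lower bound on $d$. By Lemma~\ref{lem:koebe}, $g_n(W)$ contains a ball around $x_n\in P$ of radius $r\asymp d_n$. On this ball $Dg_n^{-1}\asymp d/d_n$ and $|Ng_n^{-1}|\le C/d_n$. Compose the germ from Lemma~\ref{lem:hyp}(b) with $g_n^{-1}$.
\end{proof}

The supremum of $w$ over a cusp is $1$, and it is attained by (a). So \emph{there are finitely many cusps}. The bound on $Z$ also gives
\begin{equation}\label{poincare}
\sum_yw(y)^{1+\e}\le2K/\e,\qquad0<\e\le1.
\end{equation}

\subsection{Stabilizers of cusp points}

\begin{lemma}\label{lem:rigid}
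Suppose $\Gamma$ has a cusp, and put $\e_0=1/(4KC_2)$. Let $\gamma\in\Gamma$ be defined on a closed arc of length at most $\delta$. If $\gamma$ fixes the endpoints and $|D\gamma-1|\le\e_0$ on the arc, then $\gamma$ is the identity there.
\end{lemma}

\begin{proof}
Otherwise let $J$ be a component of the set of points moved by $\gamma$. Proposition~\ref{prop:sep}(b), with $w(z)=1$, gives $y\in J$ with $w(y)\ge d/C_2$ and $0<|\gamma(y)-y|\le2\e_0d$. Since $w(\gamma y)\ge d/(2C_2)$, this contradicts Proposition~\ref{prop:sep}(a).
\end{proof}

\begin{lemma}\label{lem:N}
Let $w(\xi)=1$ and $\kappa(\xi)\ge2$. Then $\sup_{g\in\Gamma}|Ng(\xi)|<\infty$.
\end{lemma}

\begin{proof}
Germs fixing $\xi$ have the $2$-jet of the identity. So $\nu(g\xi):=Ng(\xi)$ is a well-defined function on the orbit $\Gamma\xi$, and
\begin{equation}\label{nu}
\nu(\varphi y)=\nu(y)+N\varphi(y)\,w(y).
\end{equation}
Let $I_y\subset\R$ be the closed interval of center $\nu(y)$ and radius $C_2w(y)$. Along a word from $\xi$ to a point $y'$, these intervals cover the segment from $0$ to $\nu(y')$.

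Suppose $\nu$ is unbounded. The Vitali covering lemma gives disjoint intervals $I_{y_1},\dots,I_{y_m}$ such that the numbers $\lambda_i=w(y_i)/(KC_2)<1$ have sum greater than $1$. Choose $\beta>1$ with $\sum\lambda_i^\beta\ge1$.

For $t$ at most some $t_0$, the points of weight at least $t$ cut $\T$ into $Z(t)$ arcs of length at most $\delta$. Apply Proposition~\ref{prop:sep}(b) to each arc, with $z=y_i$. By \eqref{nu} we obtain $Z(t)$ distinct points $y$ with $w(y)\ge\lambda_it$ and $\nu(y)\in I_{y_i}$. Different values of $i$ give different points. Hence
\[Z(t)\ge\sum_iZ(t/\lambda_i),\qquad t\le t_0\min_i\lambda_i.\]
By induction on the scale, $t^\beta Z(t)$ is bounded below by a positive constant on $(0,t_0]$. This contradicts $Z(t)\le K/t$.
\end{proof}

\begin{proposition}\label{prop:star}
Let $\xi$ be a cusp point. On each side of $\xi$, some germ of $\Gamma$ fixing $\xi$ has no other fixed point near $\xi$.
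\end{proposition}

\begin{proof}
We may assume $w(\xi)=1$ and, the other case being clear, $\kappa(\xi)\ge2$. We treat the right side. For each $y\in\Gamma\xi$ fix a shortest word $g_y$ taking $\xi$ to $y$.

We claim that for some $r\le\delta/4$, every shortest word $g$ is defined on $I=[\xi-r,\xi+r]$ and satisfies there
\[|Ng|\le C,\qquad w(g\xi)/2\le Dg\le2w(g\xi).\]
Assume this for the proper initial subwords of $g$. Then $g$ is defined on $I$. The subwords send $\xi$ to distinct points, so $|\Sch g|\le4C_0\sum_yw(y)^2\le8C_0K$ on $I$. By Lemma~\ref{lem:N}, $Ng(\xi)$ is bounded. The equation $DNg=\Sch g+\frac12(Ng)^2$ then bounds $Ng$ on $I$, if $r$ is small independently of $g$. Decreasing $r$ once more gives the bounds on $Dg$ and proves the claim.

Now consider the loops
\[\gamma=g_{s(y)}^{-1}\,s\,g_y,\qquad s\in S,\quad y\in\Gamma\xi\cap V_s^{\delta/2}.\]
By the claim they are defined on a common neighborhood of $\xi$, with uniformly bounded nonlinearity. They fix $\xi$ with derivative $1$. Choose a cusp point $\eta>\xi$ so close to $\xi$ that they all satisfy $|D\gamma-1|\le\e_0/3$ on $[\xi,\eta]$. As $w(\gamma\eta)\ge w(\eta)/2$, the point $\gamma(\eta)$ takes finitely many values. By Lemma~\ref{lem:rigid} its value determines $\gamma$ on $[\xi,\eta]$. So the loops have finitely many restrictions to $[\xi,\eta]$.

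Suppose each loop has a fixed point in $(\xi,\eta]$. By Lemma~\ref{lem:rigid}, all loops are then the identity on some short arc $A=(\xi,\xi+t)$. Thus $sg_y=g_{s(y)}$ on $A$ whenever $g_y(A)$ meets $V_s$. By induction on word length, every germ of $\Gamma$ at a point of $A$ is the germ of some $g_y$. So $w\ge1/2$ on $A$, contradicting Proposition~\ref{prop:sep}(a).
\end{proof}

\section{The transfer operator and polar parts}\label{sec:transfer}

Choose one point of weight $1$ in each cusp, and let $F$ be the resulting finite, possibly empty, set. Conjugating $\Gamma$ by a smooth diffeomorphism $\psi$ whose derivative is maximal on $F$ multiplies the weights by $D\psi/\max D\psi$. Only finitely many points have weight at least $1/2$, so we may and do assume that
\[w=1\text{ on }F,\qquad w<1/2\text{ outside }F.\]

\subsection{Inverse branches}

\begin{lemma}\label{lem:branches}
There are $0<r\le\delta/2$, countably many $\varphi_i\in\Gamma$ defined on open arcs $O_i$, and a smooth partition of unity $(\chi_i)$ on $\T\setminus F$ with the following properties. We have $\supp\chi_i=\varphi_i(Y_i)$ with $Y_i$ compact and, writing $\lambda_i=\sup D\varphi_i$:
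\begin{itemize}
\item[(a)] $Y_i^{2r}\subset O_i$, $\lambda_i\le1/2$ and $\sum\lambda_i<\infty$;
\item[(b)] for each $m$, the norms $\|N\varphi_i\|_{C^m}$ and $\|\chi_i\circ\varphi_i\|_{C^m}$ are bounded independently of $i$;
\item[(c)] the arcs $\varphi_i(O_i)$ form a locally finite family in $\T\setminus F$, each of them meets a bounded number of the others, and $\lambda_i\asymp\lambda_j$ when two of them meet.
\end{itemize}
\end{lemma}

\begin{proof}
For each side of each $\xi\in F$, Proposition~\ref{prop:star} gives $f\in\Gamma$ which attracts that side to $\xi$. If $\kappa(\xi)<\infty$, we take $f=\gamma^{\pm1}$ for a fixed germ $\gamma$ realizing the order.

Choose a smooth $\chi\ge0$, compactly supported in the one-sided basin, such that $\sum_{n\ge0}\chi\circ f^{-n}$ is at most $1$ and equals $1$ near $\xi$ on that side. Let $O\supset\supp\chi$ be an open arc, relatively compact in the basin. The arcs $f^n(O)$ have bounded overlap. So the maps $f^n|_O$ have bounded distortion, $\sum_n\sup_ODf^n<\infty$, and Lemma~\ref{lem:standard} applies. Use the pairs $(f^n|_O,\ \chi\circ f^{-n})$ for all $n\ge n_0$, with $n_0$ large.

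What remains of the function $1$ has compact support in $\T\setminus F$. At each point of this support some element of $\Gamma$ has derivative greater than $2$. So finitely many further branches complete the family.
\end{proof}

Given $x\notin F$, choose $i$ with $\chi_i(x)>0$, pass to $\varphi_i^{-1}(x)$, and repeat as long as the point is not in $F$. After $k$ steps we have a composition $\Phi=\varphi_{i_1}\cdots\varphi_{i_k}$. It is defined on the ball of radius $r$ around the point reached, and sends the center to $x$. It satisfies $D\Phi\le2^{-k}$, and by Lemma~\ref{lem:standard}
\begin{equation}\label{charts}
\|N\Phi\|_{C^m}\le C_m\qquad\text{for all }m.
\end{equation}
Each step at least doubles the weight. So the process stops if and only if $x$ is a cusp point.

For $\xi\in F$ and $y\in\Gamma\xi$ we fix one such composition $\Phi_y$ with $\Phi_y(\xi)=y$, taking $\Phi_\xi=\mathrm{id}$. Then $D\Phi_y(\xi)=w(y)$.

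\subsection{The operator}

For $0\le\e\le1$ put
\[g^*_\e\omega=(\omega\circ g)(Dg)^{1+\e},\qquad\cL_\e\omega=\sum_i(\varphi_i)^*_\e(\chi_i\omega),\qquad\cL=\cL_0.\]
Let $X_m$ be the Sobolev space $W^{m,1}(\T)\subset C^{m-1}(\T)$, for $m\ge1$. The $i$th term of $\cL_\e$ has norm at most $C_m\lambda_i$ on $X_m$ and on $C^m$. So $\cL_\e$ is bounded on these spaces, and $\cL_\e\to\cL$ in norm as $\e\to0$. The operator $\cL$ is positive and preserves integrals.

\begin{lemma}\label{lem:fredholm}
The operator $I-\cL$ is Fredholm on each $X_m$, and its range in $C^\infty(\T)$ has finite codimension. Every distribution fixed by $\cL^*$ belongs to $L^\infty$. There is a smooth $h\ge0$ with $\int h=1$ and $\cL h=h$.
\end{lemma}

\begin{proof}
We argue as usual for piecewise expanding maps. In $D^m\cL\omega$, the terms involving $D^m\omega$ have total $L^1$-norm at most $2^{-m}\|D^m\omega\|_1$. By Lemma~\ref{lem:branches}(b) and (c), the others are bounded by $C\sum_{j<m}\|D^j\omega\|_1$. Interpolating and iterating, we get
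\begin{equation}\label{LY}
\|D^m\cL^n\omega\|_1\le(3/4)^n\|D^m\omega\|_1+C_m\|\omega\|_1,\qquad\|\cL^n\omega\|_1\le\|\omega\|_1.
\end{equation}
By \cite{He}, the essential spectral radius of $\cL$ on $X_m$ is at most $3/4$. So $I-\cL$ is Fredholm of index zero.

If $\cL^*u=u$, then \eqref{LY} gives $|\langle u,\omega\rangle|\le C\|\omega\|_1$, so $u\in L^\infty$. In particular the cokernel of $I-\cL$ does not depend on $m$, and hence neither does its kernel. A smooth form annihilated by $\ker(I-\cL^*)$ therefore has a smooth preimage. Finally, take for $h$ a limit of Ces\`aro averages of $\cL^n1$.
\end{proof}

\subsection{Polar parts}

The \emph{polar part} of $u\in\I(\Gamma)$ is $\pi(u):=u-\cL^*u$. If $\omega$ vanishes near $F$, then $\omega-\cL\omega$ is a finite sum of elements of $B^1$. Hence $\pi(u)$ is supported on $F$.

\begin{lemma}\label{lem:liouville}
We have $\pi(u)=0$ if and only if $u$ is constant.
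\end{lemma}

\begin{proof}
Constants are fixed by $\cL^*$. Conversely, if $\pi(u)=0$ then $u\in L^\infty$. There are only countably many cusp points, so $u$ has a Lebesgue point $x$ which is not one of them. The compositions \eqref{charts} map balls of radius $r$, with bounded distortion, onto arbitrarily small neighborhoods of $x$. By invariance, $u=u(x)$ almost everywhere on a limit of these balls. By minimality, $u$ is constant.
\end{proof}

\begin{lemma}\label{lem:local}
If $\omega$ vanishes near the flat points of $F$, and $\omega(x)=O(|x-\xi|^{\kappa(\xi)})$ at the other points $\xi\in F$, then $\omega-\cL\omega\in B^1$.
\end{lemma}

\begin{proof}
Consider $\xi\in F$ with $k=\kappa(\xi)<\infty$. Take $\xi=0$, and let $\gamma(x)=x+ax^{k+1}+\cdots$ be the germ chosen in Lemma~\ref{lem:branches}. We recall why $U\circ\gamma-U=\Omega$ has a smooth local solution for $\Omega(x)=\int_0^x\omega=O(x^{k+1})$.

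Since $\gamma(x)^j-x^j=jax^{j+k}+\cdots$, there is a formal solution. By Borel's lemma we may therefore assume that $\Omega$ is flat. On a side where $f=\gamma^{\pm1}$ is attracting, take $U=-\sum_{j\ge0}\Omega\circ f^j$ if $f=\gamma$, and $U=\sum_{j\ge1}\Omega\circ f^j$ otherwise. On this side $0<Df\le1$ near $0$, and
\[|f^j(x)|\le C(|x|^{-k}+j)^{-1/k},\qquad|D^mf^j|\le C_m(1+j)^{m-1}\quad(m\ge1).\]
The second bound follows by induction from the chain rule. So the series converges in $C^\infty$ to a function which is flat at $0$.

Let $\eta$ be $DU$ cut off to a very small neighborhood of $0$. Then $\beta=\gamma^*\eta-\eta$ belongs to $B^1$ and equals $\omega$ near $0$. The contribution of each side to $\cL\beta$ is $\chi\sum_{n\ge n_0}(f^n)^*\beta$. This telescopes to zero, because on $\supp\chi$ the forms $(f^n)^*\eta$ vanish for $n\le n_0+1$ and tend to zero as $n\to\infty$. Hence $\beta-\cL\beta\in B^1$. After subtracting such a $\beta$ at each point, $\omega$ vanishes near $F$.
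\end{proof}

Let $\Pi$ be the space of distributions supported on $F$ whose order at each $\xi$ is less than $\kappa(\xi)$. It has dimension $\kappa(\Gamma)$.

\begin{proposition}\label{prop:upper}
We have $\pi(\I(\Gamma))\subset\Pi$, and the inclusion is strict if $F\ne\emptyset$. If $\kappa(\Gamma)<\infty$, then $B^1$ has finite codimension.
\end{proposition}

\begin{proof}
The inclusion follows from Lemma~\ref{lem:local}. If $\kappa(\Gamma)<\infty$, that lemma applies to a subspace of finite codimension. Together with Lemma~\ref{lem:fredholm}, this gives the last assertion.

Every $\pi(u)$ annihilates $h$. If $F\neq\emptyset$, then $h(y)>0$ at some cusp point $y$. Since $h\ge\varphi_i^*(\chi_ih)$, the function $h$ is positive at every point of the process leading from $y$ to some $\xi\in F$. So evaluation at $\xi$ belongs to $\Pi$ and is not a polar part.
\end{proof}

\section{Eisenstein series}\label{sec:eisenstein}

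The series below are normalized to have zero mean. The next lemma shows that this alone keeps them bounded as $\e\to0$.

\begin{lemma}\label{lem:compact}
Let $\e_n\to0$ and $u_n\in X_m^*$. Suppose that $\langle u_n,1\rangle=0$, that $u_n-\cL_{\e_n}^*u_n$ is bounded in $X_m^*$, and that
\[\langle u_n,s^*_{\e_n}\eta-\eta\rangle\to0\]
for all $s\in S$ and all smooth $\eta$ supported in $s(\overline{V_s})$. Then $(u_n)$ is bounded in $X_m^*$, and its weak limits belong to $\I(\Gamma)$.
\end{lemma}

\begin{proof}
The second assertion follows from the first, because $s^*_\e\eta\to s^*\eta$ in $C^\infty$. Suppose $\|u_n\|\to\infty$ along a subsequence, and put $v_n=u_n/\|u_n\|$. Then $(I-\cL^*)v_n\to0$. As $I-\cL^*$ is Fredholm, a subsequence converges in norm to some $v\ne0$. This $v$ is invariant, has zero polar part and has zero mean. That contradicts Lemma~\ref{lem:liouville}.
\end{proof}

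\subsection{Poles at the cusps}

\begin{proposition}\label{prop:lower}
We have $\dim\pi(\I(\Gamma))\ge\kappa(\Gamma)-1$.
\end{proposition}

\begin{proof}
For $\varpi=\sum_{\xi\in F}\varpi_\xi\in\Pi$, with $\varpi_\xi$ supported at $\xi$, and for $0<\e\le1$, define
\[\langle E_\e\varpi,\omega\rangle=\sum_{\xi\in F}\ \sum_{y\in\Gamma\xi}\big\langle\varpi_\xi,(\Phi_y)^*_\e\omega\big\rangle .\]
If $\varpi$ has order less than $m$, the series converges absolutely in $X_m^*$, by \eqref{charts} and \eqref{poincare}.

If $\gamma\in\Gamma$ fixes $\xi$, then $\gamma^*_\e\theta-\theta$ vanishes at $\xi$ to order $\kappa(\xi)$ for every smooth $\theta$. So the term indexed by $y$ does not change when $\Phi_y$ is replaced by another germ sending $\xi$ to $y$. Reindexing the series gives
\[\langle E_\e\varpi,g^*_\e\eta\rangle=\langle E_\e\varpi,\eta\rangle\]
for $g\in\Gamma$ and $\eta$ compactly supported in the range of $g$.

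Apply this with $g=\varphi_i$ and $\eta=\chi_i\omega$, and sum over $i$. The double series converges absolutely, since $\sum\lambda_i<\infty$. We recover all the terms of $\langle E_\e\varpi,\omega\rangle$ except those with $y\in F$. Thus
\[(I-\cL_\e^*)E_\e\varpi=\varpi.\]

Let $\Pi'\subset\Pi$ have finite dimension $k\geq2$, and fix a scalar product on it. For each $\e$, choose $k-1$ orthonormal vectors of $\Pi'$ in the kernel of $\varpi\mapsto\langle E_\e\varpi,1\rangle$. Let $\e\to0$ along a sequence for which these vectors converge. By Lemma~\ref{lem:compact}, their Eisenstein series accumulate on elements of $\I(\Gamma)$. The polar parts of these elements are the $k-1$ orthonormal limit vectors.
\end{proof}

\subsection{Poles near a flat cusp}

\begin{proposition}\label{prop:unstable}
If $\Gamma$ has a flat cusp, then $B^1$ is not closed.
\end{proposition}

\begin{proof}
Let $\xi=0\in F$ be flat. For small $t\ge0$ and for $0<\e\le1$, define a finite positive measure by
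\[\langle\nu_{t,\e},\omega\rangle=\sum_{y\in\Gamma\xi}\big((\Phi_y)^*_\e\omega\big)(t).\]
We first show that it is almost invariant.

Let $g$ be an element of $S$ or one of the $\varphi_i$, and put $Y_g=\overline{V_g}$ or $Y_g=Y_i$ accordingly. For $y\in\Gamma\xi\cap Y_g^r$, the maps $g\Phi_y$ and $\Phi_{g(y)}$ have the same value and derivative at $0$, and both satisfy uniform bounds of the form \eqref{charts}. So the loops
\[\gamma=(g\Phi_y)^{-1}\Phi_{g(y)}\]
are defined on a common neighborhood of $0$, and are uniformly bounded in every $C^m$. They are all infinitely tangent to the identity at $0$. Hence
\[\sigma(t):=e^{-1/t}+\sup_\gamma\big(|\gamma(t)-t|+|D\gamma(t)-1|\big)=O(t^m)\quad\text{for every }m.\]

Let $\eta$ be supported in $g(Y_g)$. We have $(\Phi_{g(y)})^*_\e\eta=\gamma^*_\e(\Phi_y)^*_\e g^*_\e\eta$. So the term $y$ of $\langle\nu_{t,\e},g^*_\e\eta\rangle$ and the term $g(y)$ of $\langle\nu_{t,\e},\eta\rangle$ differ by at most
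\[C\sigma(t)\,w(y)^{1+\e}\,\|g^*_\e\eta\|_{C^1}.\]

For small $t$, this pairing accounts for all nonzero terms of the two series, except the term $\xi$ of the second when $g=\varphi_i$. For the first series, and for $g\in S$, this follows from $|\Phi_y(t)-y|\le t$. For $g=\varphi_i$, suppose $y'\ne\xi$ and $\Phi_{y'}(t)\in\supp\chi_i$, and let $\varphi_j$ be the outermost factor of $\Phi_{y'}$. Lemma~\ref{lem:branches}(c) gives
\[|\Phi_{y'}(t)-y'|\le\lambda_jt\le C\lambda_it.\]
So $y'\in\varphi_i(Y_i^r)$ if $t$ is small, uniformly in $i$. Note also that $\Phi_{y'}(t)\notin F$ for $y'\ne\xi$.

Sum over $y$ using \eqref{poincare}. For the branches, take $\eta=\chi_i\omega$ and sum over $i$ as well. We obtain
\begin{align}
|\langle\nu_{t,\e},s^*_\e\eta-\eta\rangle|&\le C\e^{-1}\sigma(t)\|\eta\|_{C^1},\label{almost1}\\
|\langle\nu_{t,\e},\omega-\cL_\e\omega\rangle-\omega(t)|&\le C\e^{-1}\sigma(t)\|\omega\|_{C^1}.\label{almost2}
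\end{align}
For $t=0$ the left sides vanish, as in Proposition~\ref{prop:lower}.

Now take $\e=\sqrt{\sigma(t)}$ and put $u_t=\nu_{t,\e}-c_t\nu_{0,\e}$, where $c_t$ is chosen so that $\langle u_t,1\rangle=0$. By \eqref{charts}, $c_t$ is bounded. Lemma~\ref{lem:compact} shows that $u_t$ stays bounded in $X_2^*$ as $t\to0$. Since $\|s^*\eta-s^*_\e\eta\|_{C^2}\le C\e\|\eta\|_{C^2}$, estimate \eqref{almost1} gives
\begin{equation}\label{defect}
|\langle u_t,s^*\eta-\eta\rangle|\le C\e\|\eta\|_{C^2}.
\end{equation}

Fix a smooth $\beta$ supported in $(1/2,2)$ with $\beta(1)=1$, and put
\[\beta_t(x)=\beta(x/t),\qquad\omega_t=\beta_t-\cL\beta_t.\]
Then $\omega_t\in B^1$ and $\|\omega_t\|_{C^m}\le C_mt^{-m}$. The branches with $\chi_i\beta_t\ne0$ have their images in $(0,Ct)$, so their $\lambda_i$ add up to at most $Ct$. It follows that $\cL\beta_t$ and $\cL_\e\beta_t$ have $C^2$-norm $O(t)$. By \eqref{almost2},
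\[\langle u_t,\omega_t\rangle=1+O(\e/t)+O(t)\to1.\]
If $B^1$ were closed, Lemma~\ref{lem:soft}(b) and \eqref{defect} would give $|\langle u_t,\omega_t\rangle|\le C\e t^{-m}$ for some fixed $m$. This tends to $0$, a contradiction.
\end{proof}

\section{Proof of Theorems A and B}

\subsection{Theorem A}

The assertions about cusps are contained in Propositions~\ref{prop:sep} and~\ref{prop:star}. By Propositions~\ref{prop:upper} and~\ref{prop:lower}, the space $\pi(\I(\Gamma))$ has dimension $\max\{0,\kappa(\Gamma)-1\}$. By Lemma~\ref{lem:liouville}, the kernel of $\pi$ is $\R$. This gives $\dim\I(\Gamma)$, and Lemma~\ref{lem:soft}(c) gives the bounds on $\dim\D(\Gamma)$.\qed

\subsection{Theorem B}

By Lemma~\ref{lem:soft}(a), (ii) implies (i), and (i) implies that $B^1$ is closed. If there is no invariant probability measure, the remaining implications are Propositions~\ref{prop:upper} and~\ref{prop:unstable}, again combined with Lemma~\ref{lem:soft}(a). So assume that $\Gamma$ preserves $\mu$ and is generated by commuting diffeomorphisms $s_1,\dots,s_d$ with rotation numbers $\theta_j$.

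Suppose $\Gamma$ is Diophantine. Commuting $C^\infty$ circle diffeomorphisms whose rotation numbers satisfy this condition are simultaneously $C^\infty$-conjugate to rotations. This is the Herman--Yoccoz theorem \cite{Yo} for one map and the Fayad--Khanin theorem \cite{FK} for several, which we may apply to a torsion-free subgroup of finite index. For rotations and $\int\phi=0$, equation \eqref{CE} is solved by
\[\hat u_j(k)=\hat\phi(k)\,\frac{e^{-2\pi ik\theta_j}-1}{\sum_l|e^{2\pi ik\theta_l}-1|^2},\qquad k\ne0.\]
So $\dim H(\Gamma)=1$.

Conversely, suppose $B^1$ is closed. By \eqref{AK} and the open mapping theorem, there are $m,C$ such that every $\omega$ with $\int\omega=0$ can be written as
\begin{equation}\label{solve}
\omega=\sum_j(s_j^*\eta_j-\eta_j),\qquad\|\eta_j\|_{C^1}\le C\|\omega\|_{C^m}.
\end{equation}
Fix $q\ge1$ and put $\e=\max_j\dist(q\theta_j,\Z)$. Let $f_j$ be a lift of $s_j^q$ whose rotation number is closest to $0$, and define
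\[L_j(z)=\sum_{i=0}^{q-1}\big|(f_j-\mathrm{id})(s_j^iz)\big|.\]
The function $f_j-\mathrm{id}$ is identically zero or nowhere zero, and its $\mu$-integral is the rotation number of $f_j$. So $\int L_j\,d\mu\le q\e$.

We claim that, when $L=L_j(z)$ is smaller than a constant independent of $q$,
\begin{equation}\label{Df}
|Df_j(z)-1|\le C\sqrt L.
\end{equation}
We may assume $f_j\neq\mathrm{id}$. Put $\ell=|f_j(z)-z|$. The first $q$ images under $s_j$ of the arc between $z$ and $f_j(z)$ have total length $L$. So $\ell\sum_{i<q}Ds_j^i(z)\le CL$.

Let $I$ be the arc of center $z$ and radius $\ell/\sqrt L$. By induction on $i\le q$, the oscillation of $\log Ds_j^i$ on $I$ is at most $C\sqrt L\le1$: the bound $1$ for the earlier iterates shows that their images of $I$ have total length at most $C\sqrt L$. On the other hand $f_j-\mathrm{id}$ has no zero in $I$, so $|Df_j-1|\le\sqrt L$ somewhere in $I$. This proves \eqref{Df}.

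For $n\in\{0,\dots,q-1\}^d$ put $g_n=s_1^{n_1}\cdots s_d^{n_d}$. By averaging over $\mu$, there is a point $x$ with
\[\sum_{j,n}L_j(g_nx)\le\Lambda:=dq^{d+1}\e.\]
If $\Lambda$ is not small, we already have $\e\ge cq^{-d-1}$. Otherwise, let $u$ be the probability measure proportional to $\eta\mapsto\sum_n(g_n^*\eta)(x)$. Telescoping in $n_j$ and using \eqref{Df}, we get
\[|\langle u,s_j^*\eta-\eta\rangle|\le C\sqrt\Lambda\,\|\eta\|_{C^1}.\]

The support of $u$ misses an arc of length $q^{-d}$. Take a bump function $\beta$ in this arc with $\int\beta=1$ and $\|\beta\|_{C^m}\le Cq^{d(m+1)}$. Applying \eqref{solve} to $\omega=1-\beta$ yields
\[1=\langle u,\omega\rangle\le C\sqrt\Lambda\,q^{d(m+1)}.\]
So $\e\ge cq^{-\tau}$ with $c,\tau$ independent of $q$, and $\Gamma$ is Diophantine.\qed

\subsection{Systems that are not locally discrete}

We finish with a case in which there is no obstruction at all. The rescaling argument is a variant of the construction of local flows in \cite{Re}.

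\begin{proposition}\label{prop:nondiscrete}
Let $\Gamma$ be a minimal system without invariant probability measure. Suppose that elements $\gamma_n\in\Gamma$ converge to the identity in $C^\infty$ on an open arc $I$, and that none of them is the identity on a fixed compact subarc $I'$. Then $H(\Gamma)=0$.
\end{proposition}

\begin{proof}
If there were a cusp, Proposition~\ref{prop:sep}(a) would force $\gamma_n$ to fix any given finite set of cusp points in $I$, for large $n$. By Lemma~\ref{lem:rigid}, $\gamma_n$ would be the identity on $I'$. So there is no cusp, and by Theorem B it suffices to show that every $T\in\D(\Gamma)$ vanishes.

Choose $x_n\in I'$ with $v_n=\gamma_n(x_n)-x_n\ne0$. By a diagonal argument, choose $\ell_n\to0$ such that
\[v_n/\ell_n\to0\qquad\text{and}\qquad\ell_n\|\gamma_n-\mathrm{id}\|_{C^m}/v_n\to0\quad\text{for every }m,\]
the norms being taken on a compact neighborhood of $I'$. There are finitely many branches $\varphi_i$. So \eqref{charts} provides maps $\Phi_n$ sending the center of a ball of radius $r$ to $x_n$, with $D\Phi_n\asymp\ell_n$. Along a subsequence, $\Psi_n=(\Phi_n-x_n)/\ell_n$ converges in $C^\infty$, on a fixed arc, to a diffeomorphism $\Psi$.

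The distribution $(\Psi_n)_*T$ is invariant under the rescaled map
\[x\mapsto\frac{\gamma_n(x_n+\ell_nx)-x_n}{\ell_n}=x+\frac{v_n}{\ell_n}\,(1+o(1)),\]
where $o(1)$ is in the $C^\infty$ sense. In the limit, $\Psi_*T$ has zero derivative. So $T$ is a smooth density on an arc, and by minimality everywhere. Then $|T|$ is a finite invariant measure, and must vanish.
\end{proof}

\end{document}
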